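\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\eu}{\mathsf{e}}
\newcommand{\virt}{^{\mathrm{vir}}}
\newcommand{\red}{^{\mathrm{red}}}
\newcommand{\gh}{^{\mathrm{gh}}}
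\newcommand{\dual}{^{\vee}}
\newcommand{\wtil}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title[Reduced GW invariants in $K$-theory]{Reduced Gromov-Witten invariants in $K$-theory, and non-tautological ghost contributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lee and Oh decomposed the genus one virtual cycle of a projective complete intersection into a reduced class and tautological ghost contributions. We decompose the virtual structure sheaf, in integral $K$-theory, into a reduced class and universal ghost contributions, for every smooth projective variety and in every genus. In genus one we obtain a closed formula, which lifts Zinger's comparison formula to $K$-theory. The same proofs work in Chow groups. There we show that ``universal'' cannot be improved to ``tautological'' in any genus $g\geq 12$, even for projective space.
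\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $X$ be a smooth complex projective variety of dimension $n$. Fix $g,k\geq 0$ and a nonzero curve class $\beta$. The space of stable maps $\ov M_{g,k}(X,\beta)$ has a virtual fundamental class and a virtual structure sheaf \cite{Lee04}. Both receive contributions from maps with \emph{ghosts}, that is, maximal connected subcurves on which the map is constant. When $g=1$ and $X$ is a complete intersection in a projective space, Lee-Oh \cite[Theorem 1.1]{LO20} split the virtual fundamental class into a reduced part, which has the quantum Lefschetz property, and ghost parts, which are tautological. In this article we lift the splitting to $K$-theory, for all $g$ and $X$, and we show that the ghost parts do not stay tautological.

We treat two theories together. The symbol $\sH(-)$ denotes either the Grothendieck group $K_0(-)$ of coherent sheaves, with integer coefficients, or the Chow group $A_*(-)$, with $\QQ$-coefficients. Accordingly, $[-]\virt$ is the virtual structure sheaf or the virtual fundamental class, and the Euler class $\eu(F)$ is $\sum_q(-1)^q\Lambda^qF\dual$ or $c_{top}(F)$. We use the following notation.
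\begin{itemize}
\item After a birational modification of the stack of domain curves, the ghosts can be contracted in a flat family $\ov\pi:\ov C\to\wtil\fM$ of reduced curves. Let $\wtil M_{g,k}(X,\beta)$ be the space of finite maps $f$ from its fibers to $X$. The \emph{reduced class} $[\ov M_{g,k}(X,\beta)]\red$ is the push-forward of $[\wtil M_{g,k}(X,\beta)]\virt$; see Definition \ref{Def:red}.
\item Let $\fS$ be the set of connected bipartite graphs $\Gamma$ with $k$ legs and with the following decorations. The vertices on one side form a nonempty set $\sV$ of \emph{ghost vertices} $v$, of genera $h_v\geq1$. The other vertices $w$ have genera $g_w\geq0$ and nonzero effective classes $\beta_w$. We require $\sum h_v+\sum g_w+b_1(\Gamma)=g$ and $\sum\beta_w=\beta$.
\item Let $\sE$ be the set of edges of $\Gamma$, and let $I_v$, $I_w$ be the sets of legs and edges at a vertex. Using the diagonal morphism $\Delta:X^{\sV}\to X^{\sE}$, put
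$$\ov M_\Gamma:=\prod_v\ov\cM_{h_v,I_v}\times\Big(\prod_w\ov M_{g_w,I_w}(X,\beta_w)\Big)\times_{X^{\sE}}X^{\sV}.$$
Let $[\ov M_\Gamma]\red$ be the $\Aut\Gamma$-equivariant class obtained by applying $\Delta^!$ to the product of the classes $[\ov\cM_{h_v,I_v}]$ and $[\ov M_{g_w,I_w}(X,\beta_w)]\red$.
\item On $\ov M_\Gamma$, let $T_v$ be the pull-back of $T_X$ from the factor $v$ of $X^{\sV}$. Let $\ell_e$ be the tangent line at the node $e$ on the side opposite to the ghost vertex.
\end{itemize}
Identifying nodes gives a finite morphism $\iota_\Gamma:[\ov M_\Gamma/\Aut\Gamma]\to\ov M_{g,k}(X,\beta)$.

\begin{theo}\label{main}
For all $X$, $g$, $k$ and $\beta\neq0$, there is a decomposition
\begin{equation}\label{Decomp}
[\ov M_{g,k}(X,\beta)]\virt=[\ov M_{g,k}(X,\beta)]\red+\sum_{\Gamma\in\fS}\iota_{\Gamma*}\big(\Omega_\Gamma\cap[\ov M_\Gamma]\red\big),
\end{equation}
both in $K_0$ and in $A_*$, with the following properties.
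\begin{enumerate}
\item Let $L$ be very ample on $X$, and let $a,a_1,\dots,a_c\geq\max(g,1)$. The reduced class is supported on maps which become limits of maps with smooth domain when $X$ is embedded in a projective space by $L^a$. If $Q\subset X$ is a smooth complete intersection of divisors in $|L^{a_i}|$, then $[\ov M_{g,k}(Q,\beta)]\red$ is the push-forward of the refined Euler class of the vector bundle $\bigoplus_i\ov\pi_*f^*L^{a_i}$, applied to $[\wtil M_{g,k}(X,\beta)]\virt$.
\item The class $\Omega_\Gamma$ is the pull-back, along $(\ell_e,T_v)$, of an equivariant class on
$$\prod_v\ov\cM_{h_v,I_v}\times B\Gm^{\sE}\times BGL_n^{\sV}$$
which depends only on $n$ and on the ghost vertices with their legs and edges. It is determined by the recursion \eqref{Recursion}. After forgetting the action of $\Aut\Gamma$, it is a product of one class for each ghost vertex.
\end{enumerate}
\end{theo}

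In (1), $\ov M_{g,k}(Q,\beta)$ is the union over all classes on $Q$ which push forward to $\beta$. The bound on the $a_i$ is no restriction in genus one. In \eqref{Decomp} we have $g_w<g$ for every $w$, so the formula can be solved recursively for the reduced classes.

In genus one the recursion has a closed solution. Here $\Gamma$ has one ghost vertex, with a set $K$ of legs and with $m$ edges leading to vertices of genus zero. Reduced and virtual classes agree in genus zero. Let $\varpi:\wtil\cM_{1,(K,[m])}\to\ov\cM_{1,K\sqcup[m]}$ be the blow-up of Vakil-Zinger \cite{VZ08} and let $\wtil\EE$ be its twisted Hodge bundle, in the notation of \cite[Section 3.1]{LO20}. Put $T=T_v$, $\ell=\bigoplus_e\ell_e$ and $s(\ell)=c(\ell)^{-1}$.

\begin{theo}\label{genusone}
For $g=1$ and every $X$, we have, equivariantly for $\Aut\Gamma$,
\begin{align}
\Omega_\Gamma&=\sum_{i,j\geq0}(-1)^{i+j}\,\varpi_*(\wtil\EE^{\,i})\otimes\Lambda^{m+i+j}T\dual\otimes\det\ell\otimes\Sym^j\ell&&\text{in }K_0,\label{Kformula}\\
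\Omega_\Gamma&=\sum_{i,j\geq0}(-1)^{i}\,\varpi_*\big(c_1(\wtil\EE)^i\big)\,c_{n-m-i-j}(T)\,s_j(\ell)&&\text{in }A_*.\label{Aformula}
\end{align}
For a complete intersection in a projective space, the reduced class in $A_*$ is the one of \cite{LO20}.
\end{theo}

Integrating descendants against \eqref{Aformula} gives the right-hand side of Zinger's formula \cite[Theorem 1A]{Zin08}. Thus \eqref{Aformula} extends the result of Lee-Oh to all smooth projective varieties, and \eqref{Kformula} is its counterpart in quantum $K$-theory. Our ghost terms are grouped as in Zinger's formula; we compare only their sum with the sum of the ghost terms of \cite{LO20}.

The classes \eqref{Aformula} are tautological, and one would like the same in every genus. This is impossible for any reduced class supported on the main component. Let $g\geq12$, and let $\cU\subset\ov M_{g-12,\{\bullet\}}(\PP^n,d)$ be the open substack where $H^1(f^*\cO(1)(-24\,\bullet))=0$. Attaching a smooth ghost of genus $12$ embeds $W\gh:=\cM_{12,1}\times\cU$ in $\ov M_{g,0}(\PP^n,d)$. Let $W$ be the union of $W\gh$ and the locus where $H^1(f^*\cO(1))=0$. We will see that $W$ is open and that $W=W\red\cup W\gh$, where $W\red$ is the closure in $W$ of the maps with smooth domain. Write $R^*$ for the tautological ring.

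\begin{theo}\label{nontaut}
There is an integer $n_0$ such that the following holds for all $g\geq12$, $n\geq n_0$ and $d\geq2g+25$. The class $[W]\virt\in A_*(W)$ is not the sum of a class supported on $W\red$ and the push-forward of a class in the image of
$$R^*(\cM_{12,1})\otimes A^*(\cU)\longrightarrow A^*(W\gh).$$
\end{theo}

We do not decide whether the ghost classes are tautological in genera $2,\dots,11$.

\smallskip

Reduced invariants and their comparison with the standard ones are due to Zinger in genus one \cite{Zin09,Zin08}, and their quantum Lefschetz property is due to Li-Zinger \cite{LZ09}. Algebraic comparisons before \cite{LO20} include those of Chang-Li \cite{CL15} for the quintic and of Coates-Manolache \cite{CM18}, who split the genus one virtual cycle of any $X$ and evaluated the ghost terms for Calabi-Yau threefolds. Genus two quasimaps are treated in \cite{LLO}.

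In all genera, reduced invariants were defined by blowing up sheaves in \cite{HL11,CMMP}, and symplectically by Ekholm-Shende \cite{ES} for Calabi-Yau threefolds and by Xu \cite{Xu} in general. Nesterov \cite{Nes} proved an all-genus comparison with unramified maps. These works concern cycles or intersection numbers, and we know of no earlier version for virtual structure sheaves. Our definition combines the blow-ups of \cite{HL11,CMMP} with the idea of contracting ghosts, used in genus one and two in \cite{RSW19,BC23}. For $g\geq2$ it retains all maps without ghosts, including those outside the main component. We do not identify it with the other definitions in higher genus.

\subsection{Coloured curves and cuts}\label{Sect:Coloured}

A \emph{coloured curve} is a proper nodal curve $C$, possibly disconnected, whose irreducible components are divided into \emph{live} and \emph{dead} ones. It carries distinct smooth marked points of two kinds: labelled points, indexed by a subset of $[k]$, and an unordered set of \emph{auxiliary} points on live components. We require that each connected component contains a live component, and that $\omega_C^{\log}$ has positive degree on each dead component. In a family, a component of a general fiber is live exactly when its specialization contains a live component.

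These are curves weighted by the monoid $\{0,1\}$ with $1+1=1$, as in \cite{Cos06,BS22}. Their stack $\fM$ is \'etale over the stack of marked nodal curves, hence smooth. A \emph{ghost} of $C$ is a connected component of the union of the dead components.

A \emph{cut} of $C$ is a union $G$ of dead components, possibly empty, such that each connected component of $C':=\ov{C\setminus G}$ contains a live component. We put $\sE=G\cap C'$, $\sV=\pi_0(G)$ and $\ell_e=T_eC'$. The pairs $(C,G)$, with the nodes in $\sE$ kept unsmoothed, form a smooth stack $\fC$. The morphism $\fC\to\fM$ is finite and unramified, with normal bundle
$$N=\bigoplus_{e\in\sE}T_eG\otimes\ell_e.$$
The empty cuts form a copy of $\fM$.

The \emph{size} of $G$ is $\deg\omega_C^{\log}|_G$. Let $\fM_s$ (resp. $\fM_{\leq s}$) be the locus where the union of all dead components has size $s$ (resp. at most $s$). Under a small deformation this size drops if a node between a dead and a live component is smoothed, and is unchanged otherwise. So $\fM_{\leq s}$ is open, and $\fM_s$ is a smooth closed substack of it with normal bundle $N$. Moreover $\fM_s$ is the stack of cuts of size $s$ over $\fM_{\leq s}$.

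Let $\cM$ be the stack of maps $f:C\to X$ of class $\beta$ which are constant on dead components, where $C\in\fM$ is connected of genus $g$, with $k$ labelled points and no auxiliary points. It is representable and of finite type over $\fM$. The open substack where $f$ is nonconstant on every live component is $\ov M_{g,k}(X,\beta)$. It is essential for the proof that $\cM$ also contains maps which contract unstable live components.

\subsection{Virtual pull-backs}\label{Sect:Conv}

A class on a stack locally of finite type means a compatible system of classes on its quasi-compact open substacks. For Chow groups of Artin stacks we refer to \cite{Kre99,BS22}; the sources of all our Gysin maps have affine stabilizers.

The space of maps to $X$ from a flat proper family of curves has a quasi-smooth derived enhancement, with relative tangent complex $R\pi_*f^*T_X$. All our obstruction theories come from such enhancements and their fiber products, so they are compatible with composition and base change \cite{STV15}. Their virtual pull-backs, and the Gysin maps of representable morphisms between smooth stacks, are functorial and commute with proper push-forward and with each other \cite{Man12,Qu18}. A class on a smooth stack acts on $\sH$ of every stack over it. We will use the following standard facts.
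\begin{itemize}
\item[(a)] Let $\rho:Y'\to Y$ be a projective morphism of smooth stacks and let $\nu:Z\to Y$ be a morphism with $Z$ quasi-smooth. For $\gamma\in\sH(Y')$,
$$\rho_*\big(\nu^*\gamma\cap[Z\times_YY']\virt\big)=\nu^*\rho_*\gamma\cap[Z]\virt.$$
\item[(b)] Suppose that a morphism between two quasi-smooth enhancements of one stack gives a triangle $\mathbb T_1\to\mathbb T_2\to F[-1]$ of tangent complexes, with $F$ a vector bundle. Then the second virtual class is $\eu(F)$ times the first. This is the self-intersection formula for $h^1/h^0(\mathbb T_1)\subset h^1/h^0(\mathbb T_2)$.
\item[(c)] Let $u$ be a generating character of $\Gm$ and let $F$ be a vector bundle on a stack $Z$ of finite type. Then $\eu(F\otimes u)$ acts injectively on $\sH(Z\times B\Gm)$. Indeed, this group is $K_0(Z)[u^{\pm1}]$ or $A_*(Z)[c_1(u)]$, and the leading coefficient of $\eu(F\otimes u)$ is $1$.
\end{itemize}

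\subsection{Plan of the paper}

In Section \ref{Sect:Contr} we contract ghosts and define the reduced classes. In Section \ref{Sect:Bridge} we show that \eqref{Decomp} follows from the same identity for constant maps. The key step is to insert a rational bridge at every node where a ghost meets the rest of the curve. The map becomes constant near the ghost, and the automorphisms of the bridges make $\eu(N)$ a non-zero-divisor. Theorems \ref{main}, \ref{genusone} and \ref{nontaut} are proved in Sections \ref{Sect:Pf}, \ref{Sect:One} and \ref{Sect:Twelve}.

\section{Contractions of ghosts}\label{Sect:Contr}

\subsection{The ghost sheaf and its blow-up}

Let $\pi:C\to B$ be a family of coloured curves over a smooth stack, whose generic fibers have no ghosts. Marked points play no role in this subsection. Locally in the smooth topology we have $B=\Spec R$, and there is a sum of sections $D$ in the smooth locus which meets all live components and no dead one.

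The maps $H^1(\cO((j-1)D))\to H^1(\cO(jD))$ are surjective, hence bijective for $j\gg0$ since $R$ is noetherian. For such $j$ the bundle $\cO(jD)$ is globally generated. Stein factorization gives
$$C\stackrel{\tau}{\longrightarrow}\ov C\stackrel{\ov\pi}{\longrightarrow}B,\qquad\tau_*\cO_C=\cO_{\ov C},$$
where $\tau$ contracts each ghost to a point and is an isomorphism elsewhere. These properties characterize $\tau$, so it is defined over all of $B$. We call
$$\cH:=\ov\pi_*R^1\tau_*\cO_C$$
the \emph{ghost sheaf}. It is a coherent torsion sheaf. Put $U=C\setminus D$. Since $\tau(U)$ is affine, $\cH=H^1(U,\cO)$. This is the top cohomology of $U$, so it commutes with every base change.

A \emph{model} of $B$ is a projective birational morphism $\wtil B\to B$ such that $\wtil B$ is smooth and $\Fitt_0(\cH)\cdot\cO_{\wtil B}$ is invertible. By \cite[Theorem 1.2.1]{Tem12}, reduced noetherian quasi-excellent $\QQ$-schemes have a desingularization by blow-ups which is functorial for regular morphisms. Applying it to the blow-up of $\Fitt_0(\cH)$ gives the \emph{canonical model}.

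\begin{lemm}\label{Lem:flat}
Suppose that $\Fitt_0(\cH)$ is invertible on $B$.
\begin{enumerate}
\item $\ov C\to B$ is flat. For each $b\in B$, $\cO_{\ov C_b}$ is a subsheaf of $\tau_*\cO_{C_b}$, of colength $h$ at the image of a ghost of genus $h$. In particular $\ov C_b$ is reduced.
\item The formation of $\ov C$ commutes with pull-back to any smooth $B'$ over which the generic fibers have no ghosts.
\item The maps from fibers of $\ov C$ to $X$ form a closed substack of the stack of maps from fibers of $C$ which are constant on ghosts. Where $\cH=0$, the two stacks and their obstruction theories agree.
\end{enumerate}
\end{lemm}

\begin{proof}
Locally one maximal minor of a presentation matrix of $\cH$ divides all the others. By Cramer's rule, $\cH$ has a resolution $0\to R^r\to R^r\to\cH\to0$. Put $A=H^0(U,\cO)$. The complex $R\Gamma(U,\cO)$ has Tor-amplitude $[0,1]$. The triangle $A\to R\Gamma(U,\cO)\to\cH[-1]$ therefore shows that $A$ is flat, and gives for each $R$-algebra $R'$ an exact sequence
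\begin{equation}\label{TorSeq}
0\to A\otimes R'\to H^0(U_{R'},\cO)\to\Tor_1^R(\cH,R')\to0,
\end{equation}
with $\Tor_1^R(\cH,R')\subset(R')^r$. \'Etale locally at $b$, the sheaf $\cH$ is a sum over the ghosts of $C_b$. For each summand, $\Tor_1$ and $\Tor_0$ with the residue field have the same dimension, which is the genus of the ghost. This proves (1). In (2) the square matrix remains injective, so $\Tor_1$ vanishes.

For (3), let $f:C_{R'}\to X$ be constant on ghosts. It factors through $\ov C_{R'}$ as a map of topological spaces. Locally on $\Spec R'$, choose an affine open subset of $X$ containing the images of all ghosts, and generators $x_i$ of its coordinate ring. By \eqref{TorSeq}, $f$ factors as a morphism, necessarily uniquely, if and only if the $f^*x_i$ vanish in $\tau_*\cO_{C_{R'}}/\cO_{\ov C_{R'}}$. This quotient is supported at the images of the ghosts. So the condition is the vanishing of finitely many elements of $(R')^r$, whose formation commutes with base change. If $\cH=0$, then $R\tau_*\cO=\cO$ after every base change, which gives the last assertion.
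\end{proof}

Call a node \emph{live} if both of its branches are live. The next lemma says that the canonical model does not involve the smoothing parameters of live nodes.

\begin{lemm}\label{Lem:local}
Suppose that $B$ is a scheme and that $C\to B$ is everywhere versal as a family of nodal curves. Let $B_0\subset B$ be the smooth locus where a given set of live nodes persists. Then the canonical model $\wtil B$ is Tor-independent of $B_0$ over $B$, and $\wtil B\times_BB_0$ is a model of $B_0$.
\end{lemm}

\begin{proof}
Let $b\in B_0$ be a closed point, with complete local ring $\widehat R$ in $B$. Let $U_0\subset C_b$ be the complement of $D$ and of the given nodes, and let $t_i$ be the smoothing parameters of these nodes. On a curve, restriction to an open subset is surjective on $H^1$ of a coherent sheaf. By the local-to-global sequence for $\Ext$, the map
$$\Ext^1(\Omega_{C_b},\cO)\to\Ext^1(\Omega_{U_0},\cO)\oplus\bigoplus_i\CC\,\partial_{t_i}$$
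is surjective, and $\Ext^2(\Omega_{U_0},\cO)=0$. By Schlessinger's theorem the deformation functor of $U_0$ has a hull $R_0$, which is a power series ring. The surjectivity and the versality of $C$ show that $\widehat R=R_0[[t_i,y_j]]$ for some further variables $y_j$.

Over an Artinian quotient of $\widehat R$, the module $\cH$ is $H^1(\cO)$ of the induced deformation of $U_0$. Indeed $\tau(U_0)$ is still affine and contains the images of all ghosts. Passing to the limit, $\cH\otimes\widehat R$ is the pull-back of a finite $R_0$-module. The morphisms from $\Spec\widehat R$ to $B$ and to $\Spec R_0$ are regular. By functoriality, $\wtil B\times_B\Spec\widehat R$ is the pull-back of a regular scheme, projective and birational over $\Spec R_0$, on which the Fitting ideal is invertible. Setting $t_i=0$ proves both assertions.
\end{proof}

\subsection{Reduced classes}

Let $\wtil\fC\to\fC$ be the canonical model for the family $C'$, and let $\ov C{}'$ be the contraction over $\wtil\fC$. The part lying over the empty cuts is $\wtil\fM$. Let $\wtil\cM\to\wtil\fC$ be the stack of maps $f:\ov C{}'\to X$ of class $\beta$ together with points $x_v\in X$, $v\in\sV$, such that $f(e)=x_v$ whenever $e\in\sE$ lies on $v$. Here $C$ ranges over the same curves as in the definition of $\cM$. The stack $\wtil\cM$ is a fiber product of a mapping stack with $X^{\sV}$ over $X^{\sE}$. It is quasi-smooth over $\wtil\fC$, and its relative tangent complex is
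\begin{equation}\label{Tangent}
\mathrm{Cone}\Big(R\Gamma(\ov C{}',f^*T_X)\oplus\bigoplus_{v\in\sV}T_{x_v}X\to\bigoplus_{e\in\sE}T_{f(e)}X\Big)[-1].
\end{equation}
By Lemma \ref{Lem:flat}, $\wtil\cM$ is closed in $\cM\times_\fM\wtil\fC$. So the morphism $\rho:\wtil\cM\to\cM$ is projective over quasi-compact open substacks.

\begin{defi}\label{Def:red}
Let $\wtil M_{g,k}(X,\beta)$ be the part of $\rho^{-1}(\ov M_{g,k}(X,\beta))$ where the cut is empty. The reduced class is
$$[\ov M_{g,k}(X,\beta)]\red:=\rho_*[\wtil M_{g,k}(X,\beta)]\virt.$$
\end{defi}

The push-forward of $[\wtil\cM]\virt$ to $\cM\times_\fM\fC$ can be computed with any model. Indeed, two models are dominated by a third, the contractions are compatible by Lemma \ref{Lem:flat}(2), and a projective birational morphism of smooth stacks preserves both the structure sheaf and the fundamental class under push-forward. The same applies over any other smooth base whose generic fibers have no ghosts.

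\section{Reduction to constant maps}\label{Sect:Bridge}

\subsection{The universal equation}

Let $\fG$ be the stack of tuples $(G,\sE,(\ell_e),(T_v))$ of the following kind. The curve $G$ is stable, possibly disconnected or empty. Its marked points are some labelled points and an unordered set $\sE$ which meets every connected component. The $\ell_e$, $e\in\sE$, are lines, and the $T_v$, $v\in\pi_0(G)$, are vector spaces of dimension $n$. The part $\fG_s$ where $\deg\omega_G^{\log}=s$ is smooth of finite type, and $\fG_0$ is a point.

Taking $T_v=T_{x_v}X$ defines a morphism $\wtil\cM\to\fG$. Let $\Omega\in\sH(\fG)$ be any class equal to $1$ on $\fG_0$. We denote its pull-backs by the same letter, and put
$$\alpha(\Omega):=[\cM]\virt-\rho_*\big(\Omega\cap[\wtil\cM]\virt\big)\in\sH(\cM).$$
Our aim is to choose $\Omega$, independently of $X$, so that $\alpha(\Omega)=0$.

We first write down the analogue of $\alpha$ for constant maps.
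\begin{itemize}
\item Let $\fL$ be the smooth stack of coloured curves with an auxiliary point on every connected component, together with an $n$-dimensional vector space for every connected component. We regard these spaces as a bundle $T$ on $C$.
\item Let $\rho:\wtil\fL:=\fL\times_\fM\wtil\fC\to\fL$ be the projection. The stack $\wtil\fL$ also maps to $\fG$.
\item Let $\Ob:=H^1(C,T)$ on $\fL$. Let $\wtil\Ob$ on $\wtil\fL$ be $H^1$ of the complex \eqref{Tangent}, with $T$ in place of $T_X$.
\end{itemize}
Since $\ov C{}'$ has reduced fibers, $H^0$ of that complex is $H^0(C,T)$ at every point. Hence $\wtil\Ob$, like $\Ob$, is a vector bundle whose formation commutes with base change. Put
$$\delta(\Omega):=\eu(\Ob)-\rho_*\big(\Omega\cdot\eu(\wtil\Ob)\big)\in\sH(\fL).$$

The next two results apply in two cases. The \emph{geometric case} is the one above. In the \emph{constant case} we read $\cM=\fL$, $\wtil\cM=\wtil\fL$, $[\cM]\virt=\eu(\Ob)$ and $[\wtil\cM]\virt=\eu(\wtil\Ob)$, so that $\alpha=\delta$.

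\subsection{Splitting at live nodes}

Let $\fN$ be the smooth stack of coloured curves with a decomposition $C=C_1\cup C_2$ along live nodes, such that $C_2$ has no dead component and meets every connected component of $C_1$. The morphism $\gl:\fN\to\fM$ is representable and unramified. Regarding $C_1\cap C_2$ as auxiliary points on $C_1$, we also get a smooth morphism $\fN\to\fM$, $C\mapsto C_1$.

Let $C/C_1$ be the curve obtained by collapsing each connected component of $C_1$ to a seminormal point. In the geometric case, let $\cN\subset\cM\times_\fM\fN$ be the open and closed substack where $f$ has degree zero on $C_1$. It is the stack of maps from $C/C_1$, and this description defines $[\cN]\virt$. In the constant case, put $\cN=\fL\times_\fM\fN$ and $[\cN]\virt=\eu(H^1(C/C_1,T))$. In both cases the curve $C_1$, with the tangent spaces on its connected components, defines $\nu:\cN\to\fL$.

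\begin{lemm}\label{Lem:split}
On $\cN$ we have $\gl^!\alpha(\Omega)=\nu^*\delta(\Omega)\cap[\cN]\virt$.
\end{lemm}

\begin{proof}
Consider the geometric case. The class $\gl^![\cM]\virt$ is the virtual class of maps from $C$, relative to $\fN$. Composition with $C\to C/C_1$ is a morphism between two enhancements of $\cN$, and it gives the triangle
$$R\Gamma(C/C_1,f^*T_X)\to R\Gamma(C,f^*T_X)\to\nu^*\Ob[-1].$$
By (b) of Section \ref{Sect:Conv}, $\gl^![\cM]\virt=\nu^*\eu(\Ob)\cap[\cN]\virt$.

By Lemma \ref{Lem:local}, $\wtil\fC\times_\fM\fN$ is a model of the smooth stack $\fC\times_\fM\fN$, and its fundamental class (or structure sheaf) is $\gl^![\wtil\fC]$. A cut of $C$ is the same as a cut of $C_1$, and the ghost sheaves of $C'$ and $C_1'$ agree. To compute $\gl^!\rho_*(\Omega\cap[\wtil\cM]\virt)$, we may therefore replace this model by the pull-back of $\wtil\fC$ along the smooth morphism $C\mapsto C_1$.

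Over the new model we have $\ov C{}'=\ov C{}'_1\cup C_2$. A map in $\cN$ is constant on the connected components of $C_1$, so it factors through the contraction. Thus the stack to be pushed forward is $\cN\times_\fL\wtil\fL$. Its complex \eqref{Tangent} is obtained by gluing $R\Gamma(C_2,f^*T_X)$, along $C_1\cap C_2$, to the corresponding complex for $C_1$. Replacing the latter by its $H^0$ gives $R\Gamma(C/C_1,f^*T_X)$. So we have a triangle as before, with $\wtil\Ob$ in place of $\Ob$. By (b) and (a), the push-forward is
$$\rho_*\big(\nu^*(\Omega\cdot\eu(\wtil\Ob))\cap[\cN\times_\fL\wtil\fL]\virt\big)=\nu^*\rho_*\big(\Omega\cdot\eu(\wtil\Ob)\big)\cap[\cN]\virt.$$
Subtracting gives the lemma. In the constant case the two triangles give short exact sequences of obstruction bundles, and multiplicativity of $\eu$ takes the place of (b).
\end{proof}

\subsection{Rational bridges}

Define $\kappa:\fG\to\fL$ by declaring $G$ dead and attaching at each $e\in\sE$ the live curve $\ell_e\cup\{\infty\}$. It is attached at its origin, and $\infty$ is an auxiliary point. The following is a form of the injectivity argument of Atiyah-Bott \cite{AB83}.

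\begin{prop}\label{Prop:vanish}
Suppose that $\kappa^*\delta(\Omega)=0$ on $\fG_1,\dots,\fG_s$. Then, in both cases, $\alpha(\Omega)$ vanishes over every quasi-compact open substack $\fU\subset\fM_{\leq s}$.
\end{prop}

\begin{proof}
We use induction on $s$. For $s=0$ there are no ghosts, so $\rho$ is the identity and $\Omega=1$.

Let $s>0$. For $C\in\fM_s$, let $G$ be the union of all dead components. Blow up $C'\times\Aff^1$ along $\sE\times\{0\}$, declare the exceptional curves live, and glue $G\times\Aff^1$ to the proper transform of $\sE\times\Aff^1$. This construction is $\Gm$-equivariant and defines
$$\theta:\fM_s\times[\Aff^1/\Gm]\to\fM_s.$$
At $1\in\Aff^1$ it is the identity. Its restriction $\theta_0$ to $\fM_s\times B\Gm$ inserts a rational bridge at each node of $\sE$. The group $\Gm$ acts faithfully on the bridges, so $\theta$ is representable, and $\theta_0^*N=N\otimes u$ for a generating character $u$.

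Put $\cM_s=\cM\times_\fM\fM_s$. A map of degree zero on the bridges factors uniquely through their contraction, also in families. Hence $\cM_s\times[\Aff^1/\Gm]$ is an open substack of the pull-back of $\cM_s$ along $\theta$; in the constant case it is the whole pull-back. We always restrict $\theta^!$ and $\theta_0^!$ to this substack.

Choose a quasi-compact open $\fU'\subset\fM_{\leq s}$ which contains $\fU$ and the image of $(\fU\cap\fM_s)\times[\Aff^1/\Gm]$. Let $i$ be the inclusion of $\fM_s$ in $\fM_{\leq s}$. By induction and the localization sequence, over $\fU'$ we have $\alpha=i_*\gamma$ for a class $\gamma$ on $\cM_s$. Hence, over $(\fU\cap\fM_s)\times B\Gm$,
\begin{equation}\label{SelfInt}
\theta_0^!\,i^!\alpha=\eu(N\otimes u)\cap\theta_0^!\gamma.
\end{equation}
The morphism $i\circ\theta_0$ factors through $\gl$: take for $C_1$ the union of $G$ and the bridges, and take $C_2=C'$. Under this factorization $\cM_s\times B\Gm$ maps to $\cN$, and the composition with $\nu$ factors through $\kappa|_{\fG_s}$. By Lemma \ref{Lem:split} and the hypothesis, the left-hand side of \eqref{SelfInt} is zero. By (c), $\theta_0^!\gamma=0$.

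Finally, pull $\theta^!\gamma$ back to $\cM_s\times\Aff^1$. Its restrictions to $0$ and $1$ agree. The first is zero and the second is $\gamma$. So $\gamma$, and hence $\alpha$, vanishes over $\fU$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Sect:Pf}

\subsection{Construction of the ghost classes}

\begin{prop}\label{Prop:Omega}
There is a unique class $\Omega\in\sH(\fG)$, equal to $1$ on $\fG_0$, with $\kappa^*\delta(\Omega)=0$. Its pull-back under disjoint union of curves is $\Omega\boxtimes\Omega$. It vanishes wherever $G$ has a connected component of genus zero.
\end{prop}

\begin{proof}
Let $\Omega_{<s}$ agree with $\Omega$ in sizes less than $s$ and be zero otherwise. A curve in $\kappa(\fG_s)$ has no cut of size greater than $s$, and its only cut of size $s$ is $G$. For this cut $C'$ is a disjoint union of lines, each meeting $G$ once. The model is trivial there and $\wtil\Ob=0$. By the self-intersection formula, the equation $\kappa^*\delta(\Omega)=0$ on $\fG_s$ reads
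\begin{equation}\label{Recursion}
\eu\Big(\bigoplus_{e\in\sE}T_eG\otimes\ell_e\Big)\cdot\Omega|_{\fG_s}=\kappa^*\delta(\Omega_{<s}).
\end{equation}
Tensoring all $\ell_e$ with $u$ defines a morphism $\fG_s\times B\Gm\to\fG_s$ which has a section. It follows from (c) that $\eu(N)$ is a non-zero-divisor on $\fG_s$. This proves uniqueness.

Suppose that $\Omega_{<s}$ has been constructed. Choose a quasi-compact open substack of $\fL\times_\fM\fM_{\leq s}$ containing $\kappa(\fG_s)$. By the constant case of Proposition \ref{Prop:vanish}, $\delta(\Omega_{<s})$ vanishes on its part over $\fM_{\leq s-1}$. So it is the push-forward of a class $\gamma$ from the part over $\fM_s$. Then $\kappa^*\delta(\Omega_{<s})=\eu(N)\cdot\kappa^*\gamma$, and $\kappa^*\gamma$ solves \eqref{Recursion}.

Disjoint union, defined on pairs of curves with disjoint sets of labels, is \'etale on $\fL$. A cut of a disjoint union is a pair of cuts, a product of models is a model, and $\Ob$ and $\wtil\Ob$ are direct sums. Thus $\Omega\boxtimes\Omega$ and the pull-back of $\Omega$ both solve the pull-back of \eqref{Recursion}. They agree by the uniqueness argument above.

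If all connected components of $C$ have genus zero, then $\cH$, $\Ob$ and $\wtil\Ob$ vanish. So \eqref{Recursion} gives $\Omega=0$ on every nonempty $G$ whose connected components have genus zero. In general, separating the connected components of genus zero from the others identifies each component of $\fG$ with a product. The last assertion now follows from multiplicativity.
\end{proof}

\subsection{The decomposition and Condition (2)}

Take $\Omega$ from Proposition \ref{Prop:Omega}. By the geometric case of Proposition \ref{Prop:vanish}, on the quasi-compact open substack $\ov M_{g,k}(X,\beta)\subset\cM$ we have
\begin{equation}\label{OneFormula}
[\ov M_{g,k}(X,\beta)]\virt=\rho_*\big(\Omega\cap[\wtil\cM]\virt\big).
\end{equation}
A cut of a stable map determines a bipartite graph $\Gamma$, whose vertices are the connected components of $G$ and of $C'$. The cuts with graph $\Gamma$ form the stack $[\ov M_\Gamma/\Aut\Gamma]$. The empty cut contributes the reduced class to \eqref{OneFormula}, and graphs with a ghost vertex of genus zero contribute zero.

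For $\Gamma\in\fS$, let $\Omega_\Gamma$ be the pull-back of $\Omega$. We use the product of the canonical models of the connected components of $C'$, which is an $\Aut\Gamma$-equivariant model. By \eqref{Tangent}, the virtual class is then $\Delta^!$ of the product of the classes $[\ov\cM_{h_v,I_v}]$ and $[\wtil M_{g_w,I_w}(X,\beta_w)]\virt$. Its equivariant push-forward is $[\ov M_\Gamma]\red$. This proves \eqref{Decomp}. Condition (2) follows from Proposition \ref{Prop:Omega}, since \eqref{Recursion} involves $X$ only through $n$.

\subsection{Condition (1)}\label{Sect:QLP}

Let $f:\ov C\to X$ be a point of $\wtil M_{g,k}(X,\beta)$. The curve $\ov C$ is reduced and connected of arithmetic genus $g$, and $f$ is finite. We claim that
\begin{equation}\label{Vanishing}
H^1(\ov C,f^*L^a)=0\qquad\text{for }a\geq\max(g,1).
\end{equation}
We argue as in \cite{CFHR}. If the group is nonzero, there is a nonzero homomorphism $f^*L^a\to\omega_{\ov C}$. Its image is $f^*L^a|_Y$ for a subcurve $Y$, and it has finite colength in $\omega_Y\subset\omega_{\ov C}$. Comparing Euler characteristics gives
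$$a\deg(f^*L|_Y)\leq-2\chi(\cO_Y)\leq2g-2.$$
So $f^*L|_Y$ has degree one. Then $Y$ maps birationally onto a line, so $Y\cong\PP^1$. This contradicts the first inequality.

Embed $X\subset\PP^r$ by $L^a$. By \eqref{Vanishing} and the Euler sequence, the space of maps from the fibers of $\ov C$ to $\PP^r$ is smooth over $\wtil\fM$ at $f$. Since smooth curves are dense in $\wtil\fM$, the assertion on the support follows.

By \eqref{Vanishing} again, $\bigoplus_iR\ov\pi_*f^*L^{a_i}$ is a vector bundle. The equations of $Q$ give a section of it. The derived zero locus of this section is $\wtil M_{g,k}(Q,\beta)$, because mapping stacks preserve fiber products in the target. Functoriality of virtual pull-backs identifies $[\wtil M_{g,k}(Q,\beta)]\virt$ with the refined Euler class applied to $[\wtil M_{g,k}(X,\beta)]\virt$. This completes the proof of Theorem \ref{main}. \qed

\smallskip

The bound in \eqref{Vanishing} is sharp for $g\geq2$, since a double cover of a line has $f^*\cO(g-1)\cong\omega$.

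\section{Proof of Theorem \ref{genusone}}\label{Sect:One}

Let $\fL_1\subset\fL$ be the open substack of connected curves of genus one with an auxiliary point on every live component. It contains $\kappa(G)$ for each connected $G$ of genus one. Counting auxiliary points defines a smooth morphism from $\fL_1$ to the stack $\fM^w$ of weighted curves of genus one. Let $\EE$ be the Hodge bundle. We recall two facts on the blow-up $b:\wtil\fM^w\to\fM^w$ of \cite{VZ08,HL10}.
\begin{itemize}
\item It is a sequence of blow-ups with smooth centers, one for each combinatorial type $\mu$ of connected cut of genus one, taken in order of increasing size. Let $D_\mu$ denote the exceptional divisors and their pull-backs. The local equations of Hu-Li say that $b^*\cH$ is the restriction of $\EE\dual$ to $\sum_\mu D_\mu$; see \cite{HL10} and \cite[Section 1.2]{LO20}.
\item The center for $\mu$ is the pull-back of $\varpi$ to the stack of cuts of type $\mu$. On this center, $\EE_\mu:=\EE(\sum_{\mu'<\mu}D_{\mu'})$ restricts to $\wtil\EE$, and the normal bundle is $\wtil\EE\dual\otimes\ell$; see \cite{VZ08} and \cite[Section 3.1]{LO20}. The identification of the normal bundle is induced by evaluating differentials on $G$ at the points of $\sE$, so it is equivariant for permutations of these points.
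\end{itemize}
In particular $b$ is a model. The Leray sequence $0\to R^1\ov\pi_*\cO\to\EE\dual\to b^*\cH\to0$ shows that $\wtil\Ob=\EE\dual(-\sum D_\mu)\otimes T$ for the empty cut. For a connected cut of genus one, $C'$ consists of curves of genus zero which meet $G$ once, so $\wtil\Ob=0$. Every other cut has a connected component of genus zero. By uniqueness in \eqref{Recursion}, it suffices to show that
\begin{equation}\label{Telescope}
\eu(\EE\dual\otimes T)-b_*\eu\Big(\EE\dual\big(-\textstyle\sum_\mu D_\mu\big)\otimes T\Big)
\end{equation}
is the sum over $\mu$ of the push-forwards of the classes \eqref{Kformula}, respectively \eqref{Aformula}.

Write \eqref{Telescope} as the telescoping sum of the push-forwards of
\begin{equation}\label{Step}
\eu(\EE_\mu\dual\otimes T)-\eu(\EE_\mu\dual(-D_\mu)\otimes T).
\end{equation}
At the step where it is created, $D_\mu$ is the bundle of lines $\PP(\ell)$ over the center, and $\EE_\mu(D_\mu)$ restricts to $\cO_{\PP(\ell)}(-1)$ on it.

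In $K_0$, filter $\EE_\mu^q(qD_\mu)/\EE_\mu^q$ by the order of the pole. Then \eqref{Step} is the push-forward from $D_\mu$ of
$$\sum_q(-1)^{q+1}\Lambda^qT\dual\otimes\sum_{l=1}^q\wtil\EE^{\,q-l}\otimes\cO_{\PP(\ell)}(-l).$$
The push-forward of $\cO_{\PP(\ell)}(-l)$ to the center is zero for $0<l<m$, and it is $(-1)^{m-1}\det\ell\otimes\Sym^j\ell$ for $l=m+j$. Putting $i=q-l$ gives \eqref{Kformula}.

In $A_*$, let $x=-c_1(\EE_\mu)$ and $\zeta=c_1(\cO_{\PP(\ell)}(1))$. Then \eqref{Step} equals
$$\sum_qc_{n-q}(T)\big(x^q-(x-D_\mu)^q\big)=\sum_qc_{n-q}(T)\sum_{i+l=q-1}x^i\zeta^l\cap[D_\mu].$$
The class $\zeta^{m-1+j}$ pushes forward to $s_j(\ell)$, and we get \eqref{Aformula}.

Finally, use the model $b$ for maps to $\PP^r$. By \eqref{Vanishing}, $\wtil M_{1,k}(\PP^r,d)$ is smooth over $\wtil\fM^w$. By Lemma \ref{Lem:flat}(3), it is therefore the closure of the maps with smooth domain in $\ov M_{1,k}(\PP^r,d)\times_{\fM^w}\wtil\fM^w$. This is the desingularization of Vakil-Zinger. On it $\ov\pi_*f^*\cO(a)=\pi_*f^*\cO(a)$, by flat base change for $\tau_*\cO=\cO$. So the refined Euler class of Section \ref{Sect:QLP} is the one in \cite[Theorem 1.1(1)]{LO20}. \qed

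\smallskip

For a Calabi-Yau threefold, the standard and reduced genus one invariants differ by $1/12$ of the genus zero invariant \cite{Zin09}. We record the corresponding statement in $K$-theory. Let $\ov M_{0,(m)}$ be the union of the fiber products $\ov M_{0,1}(X,\beta_1)\times_X\dots\times_X\ov M_{0,1}(X,\beta_m)$ with $\beta_i\neq0$ and $\sum\beta_i=\beta$.

\begin{coro}
If $\dim X\leq3$, then
\begin{multline*}
\chi\big([\ov M_{1,0}(X,\beta)]\virt\big)-\chi\big([\ov M_{1,0}(X,\beta)]\red\big)\\
=\sum_{m\geq1,\,j\geq0}(-1)^j\chi\big([\ov M_{0,(m)}/S_m],\ \cO\virt\otimes\Lambda^{m+j}T\dual\otimes\det\ell\otimes\Sym^j\ell\big).
\end{multline*}
\end{coro}

\begin{proof}
Only terms with $m+i\leq3$ occur in \eqref{Kformula}. For $i=0$, the cohomology of $\cO$ on $\wtil\cM_{1,(\varnothing,[m])}$ consists of the constants, since this space is rational. For $m=1$ and $i=1,2$, the bundle $\wtil\EE^{\,i}$ is $\cO(i)$ on $\PP(4,6)$ and has no cohomology. For $m=2$ and $i=1$, it is $\EE$ twisted by the section of $\ov\cM_{1,2}\to\ov\cM_{1,1}$. Its derived push-forward is $\EE$, which has no cohomology.
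\end{proof}

\section{Proof of Theorem \ref{nontaut}}\label{Sect:Twelve}

In this section $\sH=A_*$. We restrict $\Omega$ to the open substack $\cM_{12,1}\times B\Gm\times BGL_n$ of $\fG$. Write $(G,p)$ for the ghost, $\psi=c_1(T_p\dual G)$ and $z=c_1(\ell\dual)$. The only cuts of $\kappa(G)$ are $\varnothing$ and $G$, so \eqref{Recursion} becomes
\begin{equation}\label{Rec12}
-(\psi+z)\,\Omega=\eu(\EE\dual\otimes T)-P(z,T),
\end{equation}
where $P(z,T)$ is $\kappa^*$ of the push-forward of $\eu(R^1\ov\pi_*\cO\otimes T)$ from the model. It is a polynomial in $z$ and the $c_i(T)$ with coefficients in $A^*(\cM_{12,1})$, of total degree $12n$. We will extract the class of the bielliptic locus from these coefficients.

\subsection{From projective space to the universal class}

\begin{lemm}\label{Lem:W}
The substack $W$ is open, $W=W\red\cup W\gh$, and $[W]\virt-[W\red]$ is the push-forward of $\Omega\cap[W\gh]$.
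\end{lemm}

\begin{proof}
Let $f:C=G\cup C'\to\PP^n$ be a point of $W\gh$, and let $\ov C$ be the contraction at any point of the model above it. By Lemma \ref{Lem:flat}(1), $\cO_{\ov C}$ has colength $12$ in $\tau_*\cO_{C'}$, concentrated at the image of the smooth point $\bullet$. A numerical semigroup with $12$ gaps contains all integers from $24$ on. Hence $\cO_{\ov C}\supset\tau_*\cO_{C'}(-24\,\bullet)$. If $D$ is the preimage of a general hyperplane, the definition of $\cU$ gives $H^1(\ov C,\cO(D))=0$.

By semicontinuity and properness of the model, this vanishing holds above all nearby maps. A nearby map outside $W\gh$ has no ghost of positive genus. For it we have $R\tau_*\cO=\cO$, and so $H^1(f^*\cO(1))=0$. Thus $W$ is open.

We have also shown that $\wtil M_{g,0}(\PP^n,d)$ is smooth over the model at all points above $W$. So the reduced class restricts to $[W\red]$, and $W\red$ contains $W\setminus W\gh$. Only one graph in \eqref{Decomp} meets $W$. On $\cU$ the reduced class is the fundamental class, since these maps are unobstructed and have no ghosts of positive genus.
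\end{proof}

Let $\eta$ be the hyperplane class of $\PP^n$.

\begin{lemm}\label{Lem:test}
Let $d\geq2g+25$, and suppose that $[W]\virt$ has a decomposition as in Theorem \ref{nontaut}. Then all coefficients of
$$P(z,T_{\PP^n})\in A^*(\cM_{12,1})[z,\eta]/(\eta^{n+1})$$
are tautological.
\end{lemm}

\begin{proof}
The stack $W\red$ has pure dimension equal to the virtual dimension, and the unobstructed locus $W\setminus W\gh$ is dense in it. So the summand supported on $W\red$ must be $[W\red]$. Let $\gamma\in A^*(W\gh)$ give the other summand. By Lemma \ref{Lem:W}, $\Omega-\gamma$ pushes forward to zero in $W$. The substack $W\gh$ is the preimage of a smooth divisor, with normal bundle $N$, in an open substack of $\fM$. Its Gysin map gives $(\psi+z)(\Omega-\gamma)=0$. By \eqref{Rec12}, $P(z,ev_\bullet^*T_{\PP^n})$ lies in the image of $R^*(\cM_{12,1})\otimes A^*(\cU)$.

We now construct a family in $\cU$ on which $z$ and $\eta$ are independent in the relevant degrees. Let $C_0$ be $\PP^1$ with a smooth curve of genus $g-12$ attached at $\infty$, and let $\Gm$ act by scaling $\PP^1$. Choose a line bundle $L$ of degrees $36$ and $d-36$ on the two components, linearized with weight zero at $0$. Let $\cP\subset\PP(H^0(L)^{n+1})$ consist of the tuples which do not vanish at $0$. Evaluation at $0$ makes it an equivariant vector bundle over $\PP^n$.

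Let $\cP'\subset\cP$ be the open subset of tuples with at most $12$ common zeros on each component, counted with multiplicity. Since $d-36\geq2(g-12)+13$, vanishing on a divisor of degree $13$ of either component imposes $13(n+1)$ independent conditions. So $\cP\setminus\cP'$ has codimension at least $13n$. Hence, in degrees at most $12n$,
\begin{equation}\label{Free}
A^*_{\Gm}(\cM_{12,1}\times\cP')=A^*(\cM_{12,1})[z,\eta]/(\eta^{n+1}),
\end{equation}
and similarly without the factor $\cM_{12,1}$. Here $z$ is the weight of $T_0\dual\PP^1$.

A tuple without base points defines, by its graph, a stable map to $C_0\times\PP^n$. Let $\widehat\cP$ be the closure of the locus of such pairs in the product of $\cP'$ with the space of these stable maps. It is proper and birational over $\cP'$. At each point of $\widehat\cP$, the domain is $C_0$ with trees of rational curves inserted at the base points. The two original components retain degrees at least $24$ and $2(g-12)+1$ in $\PP^n$. Marking $0$ therefore defines a morphism $[\widehat\cP/\Gm]\to\cU$, compatible with $z$ and $\eta$. Pull $P$ back to $\cM_{12,1}\times\widehat\cP$, push it forward to $\cM_{12,1}\times\cP'$, and use \eqref{Free}.
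\end{proof}

\subsection{Localization on a Grassmannian}

Consider the open substack of $\fM$ of curves with one auxiliary point and no labelled points which are either smooth of genus $12$, or of the form $\kappa(G)$ with $(G,p)\in\cM_{12,1}$. The latter curves form a smooth divisor $\cM_{12,1}\times B\Gm$. Let $[F/\Gm]$ be its preimage in the canonical model.

Over $F$, the curve $\ov C$ is integral of genus $12$, with normalization $\ell\cup\{\infty\}$. Let $w$ be a linear coordinate on $\ell$, and let $V$ be the space of polynomials in $w$ of degree at most $23$. Since $H^1(\ov C,\cO(23\infty))=0$, the space
$$A:=H^0(\ov C,\cO(23\infty))\subset V$$
has dimension $12$, and $V/A\cong H^1(\ov C,\cO)$. Let $\Gr$ be the Grassmannian of $12$-dimensional subspaces of $V$ containing $1$. Let $\xi$ be the push-forward of the cycle $[F]$ to $\cM_{12,1}\times\Gr$. It is effective and $\Gm$-invariant, and it does not depend on $n$. The class $P$ is the equivariant push-forward of $\eu((V/A)\otimes T)\cap\xi$.

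The fixed points of $\Gr$ are the spaces $A_S=\langle w^s:s\in S\rangle$, where $S\subset\{0,\dots,23\}$ has $12$ elements and contains $0$. Let $\xi_S\in A^*(\cM_{12,1})$ be the inhomogeneous class obtained by restricting the equivariant class of $\xi$ to $\cM_{12,1}\times\{A_S\}$ and setting $z=1$.

\begin{lemm}\label{Lem:separate}
There is an integer $n_0$ such that, if $P(z,T_{\PP^n})$ has tautological coefficients for some $n\geq n_0$, then every $\xi_S$ is tautological.
\end{lemm}

\begin{proof}
The weights of $V/A_S$ are $az$, where $a\in\{0,\dots,23\}\setminus S$. The localization formula \cite{EG98} and the Euler sequence give
$$P(1,T_{\PP^n})=\sum_Sc_{S,n}\,\xi_S\,\Phi_S(\eta)^{n+1},\qquad\Phi_S(\eta):=\prod_{a\notin S}\Big(1+\frac\eta a\Big),$$
with nonzero rational numbers $c_{S,n}$. It suffices to prove that the $\Phi_S^{n+1}$ are linearly independent modulo $\eta^{n+1}$ for $n\gg0$.

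Let $\sigma$ be a variable. The series $\Phi_S^\sigma\in\QQ[\sigma][[\eta]]$ are linearly independent over $\QQ(\sigma)$. Indeed, in a relation with polynomial coefficients, take for $\sigma$ a positive integer, and for $\eta$ a positive number at which the distinct polynomials $\Phi_S$ take distinct values. Letting $\sigma\to\infty$ shows that the relation is trivial. So the matrix of coefficients of these series has a nonzero maximal minor. This minor is a polynomial in $\sigma$ and involves finitely many powers of $\eta$. The claim follows by putting $\sigma=n+1$.
\end{proof}

\subsection{The bielliptic locus}

Let $Z\subset\cM_{12,1}$ be the locus where $p$ is a ramification point of a double cover of a curve of genus one. Let $Z_{hyp}$ be the locus of Weierstrass points on hyperelliptic curves. Both are closed, and they are disjoint because at most one involution of $G$ fixes $p$. A point of $Z$ is given by an elliptic curve $(E,o)$, a line bundle $M$ of degree $11$, and a reduced divisor in $|M^2(-o)|$ not containing $o$. Thus $Z$ is irreducible of dimension $22$.

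Let $S$ be the set of elements at most $23$ in the Weierstrass semigroup of a general point of $Z$. It has $12$ elements and contains $0,4,6,8$.

\begin{lemm}\label{Lem:biell}
The component of $\xi_S$ of dimension $22$ is a nonzero multiple of $[Z]$.
\end{lemm}

\begin{proof}
We first describe $\xi$ in coordinates, by the degeneration of Pinkham \cite{Pin74}. Take an \'etale chart $B\to\cM_{12,1}$ with a fiber coordinate $x$ along $p$, and let $t$ be the coordinate on $\Aff^1$. Blow up $G\times\Aff^1$ along $p\times\{0\}$, and take the proper transform of $p\times\Aff^1$ as the auxiliary point $\infty$. This defines a smooth morphism $B\times\Aff^1\to\fM$, with $w=t/x$.

For $t\neq0$, let $A(b,t)\subset V$ consist of the expansions in $w$ of the functions in $H^0(G_b,\cO(23p))$, with negative powers omitted. It is obtained from $A(b,1)$ by substituting $w/t$ for $w$. Expansion at $\infty$ extends $A(b,t)$ to a morphism from the model to $\Gr$, which agrees with $A$ on $F$. So $\xi$ is the fiber at $t=0$ of the closure of the graph of $A(b,t)$.

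\smallskip
\emph{The support of $\xi_S$.} Suppose that $(b,A_S)$ lies in the support of $\xi$. We claim that
\begin{equation}\label{EH}
h^0(G_b,\cO(jp))\geq\#\{s\in S:s\leq j\}\qquad(0\leq j\leq23).
\end{equation}
This is a case of the compatibility inequality of Eisenbud-Harris \cite{EH86}, and we give a direct proof. Choose $(b_i,t_i)\to(b,0)$ with $t_i\neq0$ and $A(b_i,t_i)\to A_S$. There are subspaces $E_i\subset A(b_i,t_i)$ converging to $\langle w^s:s\in S,\ s\leq j\rangle$. Split a polynomial by degree as $\phi=\phi_{\leq j}+\phi_{>j}$, and use the maximum norm on coefficients. For large $i$ we have $\|\phi_{>j}\|\leq\|\phi_{\leq j}\|$ on $E_i$. Substituting $t_iw$ for $w$ takes $E_i$ to a subspace of $A(b_i,1)$ on which $\|\phi_{>j}\|\leq|t_i|\,\|\phi_{\leq j}\|$. Any limit of these subspaces lies in $A(b,1)$ and consists of polynomials of degree at most $j$. This proves \eqref{EH}.

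Thus the first three positive elements of the Weierstrass semigroup of $p$ are at most $4$, $6$ and $8$. If the first is $2$, then $b\in Z_{hyp}$. If it is $3$, there is an element at most $8$ which is prime to $3$, and the genus is at most $7$. If the first two are $4$ and $5$, the genus is at most $6$.

In the remaining case the first two are $4$ and $6$. Functions with these pole orders define a map to $\PP^2$ by a linear system of degree $6$. Its degree onto its image divides $4$ and $6$. This degree is not one, since a plane sextic has genus at most $10$. So $G_b$ is a double cover of the normalization of a plane cubic, ramified at $p$. The cubic is not rational because $2$ is a gap. Hence $b\in Z$.

It follows that $\xi_S$ is pushed forward from a refined intersection class on $Z\sqcup Z_{hyp}$. The coarse space of $Z_{hyp}$ is a finite quotient of $\cM_{0,26}$, which is open in $\Aff^{23}$. So $A_{22}(Z_{hyp})=0$, and the component of dimension $22$ is $\epsilon[Z]$ for some $\epsilon\in\QQ$.

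\smallskip
\emph{The coefficient $\epsilon$.} We compute it near a general point of $Z$. The affine chart of $\Gr$ centered at $A_S$ has coordinates $y_{sa}$, for $s\in S\setminus\{0\}$ and $a\notin S$, given by the basis vectors $w^s+\sum_ay_{sa}w^a$. If $A(b,1)$ has coordinates $c_{sa}(b)$, then $A(b,t)$ has coordinates $y_{sa}=t^{s-a}c_{sa}(b)$.

On the fiber at $t=0$ of the closure of the graph, we therefore have $y_{sa}=0$ for $a<s$, and $c_{sa}=0$ for $a>s$. The latter equations say that the pole orders up to $23$ form the set $S$. By the classification above, they define $Z$ set-theoretically near our point. So in this chart $\xi$ is supported on $Z\times\Aff^+$, where $\Aff^+$ is the subspace with coordinates $y_{sa}$, $a>s$. Its support contains $Z\times\{0\}$, because $A(b,t)\to A_S$ for $b\in Z$.

Over the generic point of $Z$, we get a nonzero effective invariant cycle of pure dimension in $\Aff^+$. All weights of $\Aff^+$ have the same sign, so the equivariant class of this cycle is nonzero. The normal weights of $\Aff^+$ in the chart are also nonzero. Hence $\epsilon\neq0$.
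\end{proof}

Suppose now that a decomposition as in Theorem \ref{nontaut} exists, with $n\geq n_0$ and $d\geq2g+25$. By Lemmas \ref{Lem:test}, \ref{Lem:separate} and \ref{Lem:biell}, the class $[Z]$ is tautological. Its push-forward to $\cM_{12}$ is then tautological, and it is a positive multiple of the class of the locus of smooth bielliptic curves. By van Zelm \cite[Theorem 2]{vZ18}, this class is not tautological, even in cohomology. This contradiction proves Theorem \ref{nontaut}. \qed

\section*{Notations}

\begin{small}
\[
\begin{array}{l|l}
\hline
\sH,\ \eu&K_0\text{ or }A_*\text{, and its Euler class}\\
\fS&\text{the index set of bipartite graphs}\\
\fM,\ \fM_s&\text{coloured curves, and those whose dead part has size }s\\
\fC,\ \wtil\fC&\text{coloured curves with a cut, and the canonical model}\\
C',\ \sE,\ \ell_e&\text{the complement of a cut, the attaching nodes, and }T_eC'\\
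\tau:C\to\ov C,\ \cH&\text{the contraction of ghosts, and the ghost sheaf}\\
\cM,\ \wtil\cM&\text{maps from coloured curves, and from contracted cut curves}\\
\fL,\ \wtil\fL&\text{their analogues for constant maps}\\
\Ob,\ \wtil\Ob&\text{the obstruction bundles on }\fL\text{ and }\wtil\fL\\
\fG,\ \Omega&\text{the stack of tuples }(G,\sE,(\ell_e),(T_v))\text{, and the ghost class}\\
\kappa:\fG\to\fL&\text{the morphism attaching a live line at each point of }\sE\\
\hline
\end{array}
\]
\end{small}

\end{document}
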